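\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\tL}{\widetilde\Lambda}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\PA}{PA}

\begin{document}

\title{Pseudo-Anosov flows on generic Dehn fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to Goodman--Fried surgery. For every orientable cusped hyperbolic $3$-manifold $N$ and almost every Dehn filling of $N$, the cores of the filling tori are isotopic to singular orbits of every pseudo-Anosov flow on the filled manifold. It follows that surgery along the cores identifies the sets of pseudo-Anosov flows on any two generic fillings, and that almost no filling of $N$ carries an Anosov flow. When $N$ has one cusp, the exceptional slopes form a bounded subset of the Farey graph. The invariant foliations are not assumed to be orientable.
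\end{abstract}

\maketitle

\section{Introduction}

Dehn surgery is the main source of Anosov flows on hyperbolic $3$-manifolds. After Handel and Thurston \cite{HT}, Goodman \cite{Go} and Fried \cite{Fr} showed how to perform it along a closed orbit. It was later understood that the knot need not be an orbit. Foulon and Hasselblatt \cite{FH} operate on Legendrian knots, Salmoiraghi \cite{Sa} on the Legendrian-transverse knots of a bi-contact structure, and Tsang \cite{Ts} on horizontal curves of pseudo-Anosov flows. Each of these theorems produces flows on certain fillings of a knot complement. They leave open what other flows the fillings carry, and whether a different operation could produce Anosov flows for most slopes.

We answer both questions for generic fillings. Let $N$ be a compact oriented $3$-manifold with boundary tori $T_1,\dots,T_m$, $m\geq1$, whose interior is hyperbolic of finite volume. A \emph{multislope} is a tuple $s=(s_1,\dots,s_m)$ of primitive classes $s_i\in H_1(T_i;\Z)$. The filling $N(s)$ is obtained by attaching solid tori $V_i$ with meridians $s_i$. We write $K_i$ for the core of $V_i$, and $K$ for the union of the cores. A property holds for \emph{almost every} $s$ if, among the multislopes with all $|s_i|\leq R$, the proportion satisfying it tends to $1$ as $R\to\infty$. We regard Anosov flows as pseudo-Anosov flows with no singular orbit.

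\begin{maintheorem}\label{thm:1}
For almost every multislope $s$, and for every pseudo-Anosov flow $\phi^t$ on $N(s)$, the link $K$ is isotopic to a union of singular orbits of $\phi^t$.
\end{maintheorem}

The multislopes we exclude are described in Definition~\ref{def:exc}, and we call the others \emph{generic}. Theorem~\ref{thm:1} reduces the classification of flows on all generic fillings to the classification on one of them. Let $\PA(M)$ be the set of pseudo-Anosov flows on $M$, up to orbit equivalences isotopic to the identity.

\begin{maintheorem}\label{thm:2}
For any two generic multislopes $s$ and $s'$, Goodman--Fried surgery along the cores is a bijection $\PA(N(s))\to\PA(N(s'))$.
\end{maintheorem}

Gabai and Li \cite{GL} recently proved that a closed hyperbolic $3$-manifold has finitely many pseudo-Anosov flows, and Bowden and Colin \cite{BC} obtained the Anosov case by contact geometry. These results concern one manifold at a time. By Theorem~\ref{thm:2}, the number of flows is the same on all generic fillings of $N$.

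Since the orbits in Theorem~\ref{thm:1} are singular, the flow cannot be Anosov.

\begin{maincorollary}\label{cor:3}
Let $D\geq1$. For almost every $s$, no cover of $N(s)$ of degree at most $D$ carries an Anosov flow or a partially hyperbolic diffeomorphism.
\end{maincorollary}

The first hyperbolic manifolds without Anosov flows were found by ruling out foliations or circle actions \cite{RSS,CD}. The manifolds of Corollary~\ref{cor:3} often do have taut foliations: if $b_1(N)>m$, they all have positive first Betti number. The closest earlier work is Yu's study of Anosov flows on the fillings of the figure-eight knot complement \cite{Yu}, which rests on a list of branched surfaces specific to that knot. For constructions in the opposite direction, see \cite{BBMY}.

The exceptional set cannot be finite in general, because the surgeries of \cite{Go} and \cite{Sa} give Anosov flows for infinitely many slopes meeting a fixed slope once. With one cusp, every exceptional slope has a similar arithmetic form.

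\begin{maintheorem}\label{thm:4}
Suppose that $m=1$. There are slopes $r_1,\dots,r_n$ and a constant $C$ such that the conclusions of Theorems~\ref{thm:1} and~\ref{thm:2} hold for all slopes $s$, except those for which some slope $d$ satisfies
$$|d\cdot s|\leq2\qquad\text{and}\qquad |d\cdot r_j|\leq C\ \text{ for some }j.$$
The exceptions form a bounded subset of the Farey graph, and $O(R\log R)$ of them have length at most $R$.
\end{maintheorem}

We do not determine the flows on the exceptional fillings.

The proof borrows several ideas. The isotopies we use are those of Brittenham \cite{Br} and Gabai \cite{Ga2}, whose normal forms also underlie \cite{Li,GL}. Here we need a normal form that is uniform over infinitely many closed manifolds, and we obtain it without passing to the limit of an infinite isotopy. Long bands in rational Seifert surfaces are used as in Calegari and Gordon \cite{CG}, and combinatorial area as in the work of Casson and Lackenby \cite{La}. The last step combines Hatcher's argument for the finiteness of boundary slopes \cite{Ha} with the fact that the flow is tangent to its stable lamination. Related Euler class arguments appear in \cite{GL}, and in the work of Hu \cite{Hu} on co-oriented taut foliations that are assumed transverse to the core.

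\section{Stable laminations and Goodman--Fried surgery}\label{sec:background}

Let $M$ be a closed oriented hyperbolic $3$-manifold. A flow on $M$ is \emph{pseudo-Anosov} if it is Anosov away from finitely many \emph{singular} closed orbits, near which it is modeled on the suspension of a pseudo-Anosov map at a singularity with at least three prongs. See \cite{FM,AT} for precise definitions. Such a flow is transitive \cite{Mo1}, and the smooth and topological definitions agree up to orbit equivalence \cite{Sh,AT}.

\subsection{The stable lamination}
Split the weak stable foliation open along its singular leaves or, if there are none, along one simply connected leaf. Denote the resulting lamination by $\Lambda$, and its lift to the universal cover by $\tL$. We use the following standard facts \cite{GO,Mo2,FM}.

\begin{enumerate}
\item[(L1)] $\Lambda$ is nowhere dense and has no isolated leaf. Its leaves are $\pi_1$-injective planes, annuli and M\"obius bands. The leaves of $\tL$ are properly embedded planes, and distinct plaques of a small chart lie on distinct leaves of $\tL$.
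\item[(L2)] Each completed complementary region is either $\R^2\times[0,1]$ or a bundle over the circle whose fiber is an ideal polygon with at least three sides. The cores of these bundles are the singular orbits. The boundary leaves are planes or annuli.
\item[(L3)] The flow induces a continuous nowhere zero vector field $X$ tangent to $\Lambda$, which has a closed orbit on each annular leaf. So the winding number of $X$ relative to the tangent of a simple closed curve in a boundary leaf is $0$ if the curve is essential. It is $\pm1$ if the curve bounds a disc, with sign determined by the side on which the disc lies.
\item[(L4)] The orbit space of the lifted flow is a plane. The germs at infinity of stable rays in this plane have a cyclic order preserved by $\pi_1(M)$. Each leaf of $\tL$ corresponds to a line made of two such rays.
\end{enumerate}

\begin{definition}
Let $c$ be a compact arc or closed curve transverse to $\Lambda$. A \emph{gap} is a component of $c\setminus\Lambda$ with both ends on $\Lambda$. It is \emph{turning} if a lift has both ends on the same leaf of $\tL$. We call $c$ \emph{efficient} if it has no turning gap.
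\end{definition}

By (L1) there are finitely many turning gaps. A lift of an efficient path meets each leaf of $\tL$ at most once. Indeed, the half-spaces it enters are strictly nested within a chart and across a gap that is not turning, and so they are nested along the whole path. Note also that a compact disc transverse to $\Lambda$ meets it in arcs and circles, since the leaves of $\tL$ are properly embedded.

\begin{lemma}\label{lem:power}
Let $\gamma\in\pi_1(M)$ be represented by an efficient closed curve that meets $\Lambda$. If a simple closed curve in a leaf is freely homotopic to $\gamma^k$, then $|k|\leq2$.
\end{lemma}

\begin{proof}
The element $\gamma$ maps a half-space bounded by a leaf into itself. So it maps a proper interval of the cyclic order in (L4) into itself. A finite orbit of rays lies in this interval or in its complement, and $\gamma$ preserves its linear order. Every finite orbit is therefore a single ray. It follows that a leaf $\ell$ of $\tL$ preserved by $\gamma^k$, with $k\neq0$, is preserved by $\gamma$. The stabilizer of $\ell$ is a cyclic group $\langle g\rangle$, and an essential simple closed curve in the quotient leaf represents $g^{\pm1}$ or $g^{\pm2}$. Hence $|k|\leq 2$.
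\end{proof}

\subsection{Surgery along closed orbits}
Let $O=O_1\cup\dots\cup O_k$ be a link of closed orbits. The local stable half-leaves of $O_i$ meet the boundary of a tubular neighborhood in parallel curves. Their primitive class $\delta_i$ is the \emph{degeneracy slope}. If $\mu_i$ is the meridian, the first return map rotates the prongs with order $|\delta_i\cdot\mu_i|$. In particular $O_i$ is singular when this number is at least $3$.

\begin{theorem}[Goodman \cite{Go}, Fried \cite{Fr}; see also \cite{Sh,AT}]\label{thm:GF}
If $|\delta_i\cdot s_i|\geq2$ for all $i$, the filling of the exterior of $O$ along $(s_i)$ carries a pseudo-Anosov flow for which the cores are closed orbits, and whose other orbits are those of the original flow. Up to isotopy, it depends only on the isotopy class of the original flow on $M\setminus O$.
\end{theorem}

Write $\|\cdot\|$ for the Thurston norm \cite{Th2}. The next inequality is due to Gabai \cite{Ga1}, and we recall its proof.

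\begin{lemma}\label{lem:gabai}
Let $a$ be a relative $2$-dimensional homology class in the exterior of $O$, with boundary $\partial_ia$ on the torus around $O_i$. Then $|\delta_i\cdot\partial_ia|\leq2\|a\|$.
\end{lemma}

\begin{proof}
Split $\Lambda$ also along the leaves of the regular orbits in $O$. Let $S$ be a connected oriented surface in the exterior, transverse to $\Lambda$. Delete from $\Lambda\cap S$ the circles that bound discs in $S$. Define the index of a complementary region of what remains as its Euler characteristic minus half its number of cusps. The indices add up to $\chi(S)$.

A region $R$ that meets the torus around $O_i$ maps into the complementary region of $\Lambda$ containing $O_i$, once the discs bounded by the deleted circles are replaced by discs in leaves. The remaining boundary of $R$ crosses the degeneracy curves only at cusps. So these regions have at least $|\delta_i\cdot\partial_iS|$ cusps in total. If this number is positive, the remaining lamination is nonempty and these regions have $\chi\leq0$. Moreover no region has positive index: discs were deleted, and a monogon cannot occur because a cusp lies between distinct leaves of $\tL$. Hence $|\delta_i\cdot\partial_iS|\leq-2\chi(S)$. Now sum over the components of a norm-minimizing surface.
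\end{proof}

\section{Exceptional slopes}\label{sec:slopes}

The space $H=\bigoplus_iH_1(T_i;\R)$ is symplectic under the intersection form. Give it the Euclidean norm for which a union of integral bases of the summands is orthonormal. The kernel $\cL_0$ of $H\to H_1(N;\R)$ is a rational Lagrangian subspace.

\begin{definition}\label{def:exc}
Let $\cF$ be a finite family of rational Lagrangian subspaces of $H$ containing $\cL_0$, and let $C>0$. A multislope $s$ is \emph{exceptional} for $(\cF,C)$ if there are $\cL\in\cF$, an index $i$ and a nonzero class $d\in H_1(T_i;\Z)$ such that
$$|d\cdot s_i|\leq2\qquad\text{and}\qquad\dist\Big(d,\ \cL+\sum_{j\neq i}\R s_j\Big)\leq C.$$
A statement holds for \emph{generic} $s$ if there is a pair $(\cF,C)$, depending only on $N$, such that it holds whenever $s$ is not exceptional.
\end{definition}

We will enlarge $(\cF,C)$ finitely many times. Taking $d=s_i$ shows that generic slopes are as long as we wish. Likewise, given finitely many nonzero classes $r\in H_1(T_i;\Z)$, a generic $s$ has $|r\cdot s_i|>2$ for all of them.

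\begin{lemma}\label{lem:density}
Almost every multislope is generic. More generally, fix a finite cover $N'$ of $N$ and a pair $(\cF,C)$ for $N'$. Then almost no multislope of $N$ lifts to an exceptional multislope of $N'$.
\end{lemma}

\begin{proof}
The subspace $\bigoplus\R s_i$ fails to be transverse to $\cL$ exactly when a determinant vanishes. This determinant is a nonzero polynomial in $s$. To see this, choose $z_i\in H_1(T_i;\mathbb C)$ with $\sqrt{-1}\,z_i\cdot\bar z_i>0$. The form $\sqrt{-1}\,x\cdot\bar x$ is positive definite on $\bigoplus\mathbb Cz_i$ and vanishes on $\cL\otimes\mathbb C$, so these two spaces are transverse.

After discarding an arbitrarily small proportion of the multislopes, we may thus assume that $\bigoplus\R s_i$ is uniformly transverse to every member of $\cF$. A class $d$ as in Definition~\ref{def:exc} is within distance $2$ of $\R s_i$, so uniform transversality bounds $|d|$. Then $s_i$ lies on one of finitely many affine lines, and such multislopes have density zero.

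For a cover, use the same argument with the classes $z_i$ pulled back from $\partial N$.
\end{proof}

\begin{lemma}\label{lem:generic}
For generic $s$, the manifold $M=N(s)$ has the following properties for each $i$.
\begin{enumerate}
\item $M$ and $M\setminus K_i$ are hyperbolic, and the cores are distinct closed geodesics.
\item There is a connected oriented surface $S\subset N$ with $\chi(S)<0$ whose boundary on $T_j$, for $j\neq i$, consists of meridians of $V_j$. Its boundary on $T_i$ consists of coherently oriented parallel curves, which wrap a total of $p\geq60|\chi(S)|$ times around $K_i$.
\item If $K_i$ lies in a tubular neighborhood $W$ of a closed orbit of a pseudo-Anosov flow on $M$, then $K_i$ is a core of $W$ and the orbit is singular.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is the hyperbolic Dehn filling theorem \cite{Th1}.

Let $E=\{v\in\cL_0: v_j\cdot s_j=0\text{ for }j\neq i\}$. Its symplectic orthogonal is $\cL_0+\sum_{j\neq i}\R s_j$. So for $d\in H_1(T_i;\R)$,
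\begin{equation}\label{eq:dual}
\dist\Big(d,\ \cL_0+\sum_{j\neq i}\R s_j\Big)=\max\{|d\cdot v_i|: v\in E,\ |v|\leq1\}.
\end{equation}
There is a constant $c$, depending only on $N$, such that each $v\in\cL_0$ bounds a class of Thurston norm at most $c|v|$, which is rational if $v$ is.

For (2), take $d=s_i$. Genericity gives an integral class $a$ with boundary $v\in E$ and $|v_i\cdot s_i|>60\|a\|$. Represent $a$ by a norm-minimizing surface with coherently oriented boundary on each torus. One of its components that meets $T_i$ satisfies the required inequality. It is not a disc or an annulus, because $N$ is hyperbolic.

For (3), note that $K_i$ is not contained in a ball, that the core of $W$ has infinite order, and that $M$ is irreducible. So $\partial W$ is incompressible in $M\setminus K_i$. By (1) it is peripheral, and $K_i$ is a core of $W$. We may then assume that $K_i$ is the orbit. Capping off surfaces with meridian discs of the other $V_j$, Lemma~\ref{lem:gabai} gives $|\delta_i\cdot v_i|\leq2c|v|$ for $v\in E$. By \eqref{eq:dual} and genericity, $|\delta_i\cdot s_i|\geq3$.
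\end{proof}

From now on $s$ is generic, $M=N(s)$, and $\Lambda$ is the lamination of a pseudo-Anosov flow on $M$. A quantity is \emph{bounded} if it has a bound depending only on $N$.

\section{Folds and minimal position}\label{sec:folds}

\subsection{Sketch of the proof of Theorem~\ref{thm:1}}
We minimize the number of turning gaps on the edges of a $2$-complex. One can still push $\Lambda$ across an edge near a turning gap, possibly infinitely often. We show that some intersection points survive all such pushes, and that arcs in the faces join the extreme survivors to one another, with few exceptions. Many turning gaps would thus produce a large finite graph in the leaves, and the simple topology of the leaves forbids this.

Applied to a rational Seifert surface, this argument makes $K$ efficient (Section~\ref{sec:cores}). Applied to a polyhedral decomposition, it shows that $\Lambda\cap N$ is carried by one of finitely many branched surfaces (Section~\ref{sec:branched}). If $K_i$ still meets $\Lambda$, the vector field $X$ turns once relative to a meridian $s_i$. On a fixed branched surface this forces $s$ to be exceptional (Section~\ref{sec:winding}).

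\subsection{The two complexes}
By Epstein and Penner \cite{EP}, the interior of $N$ decomposes into finitely many convex ideal polyhedra. Truncating them along horospheres gives a cell decomposition of $N$, whose boundary is tiled by Euclidean polygons. We treat two complexes $\cP$ at the same time.
\begin{enumerate}
\item[(A)] $\cP$ is the surface $S$ of Lemma~\ref{lem:generic}, extended radially to $K_i$. It has one \emph{face}, $S$, and one \emph{edge}, the circle $K_i$. For $j\neq i$, the lamination meets $V_j$ in meridian discs that miss $\partial S$. Isotopies are supported away from these $V_j$.
\item[(B)] The \emph{faces} and \emph{edges} of $\cP$ are those of the truncated polyhedra that do not lie in $\partial N$. The sides of faces that lie in $\partial N$ are assumed to be efficient. Isotopies are supported in the interior of $N$.
\end{enumerate}
Isotope $\Lambda$ to be transverse to $\cP$, with the least possible number of turning gaps on the edges. We call this \emph{minimal position}. Let $\cG$ be the intersection of $\Lambda$ with the faces, and $Z$ its intersection with the edges.

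The turning gaps divide the part of $Z$ on each edge into compact sets called \emph{blocks}. We use the same words for points, blocks and arcs of an edge and for their copies on the boundary of a face. To say that two points of an arc or a disc lie \emph{on the same leaf} will always refer to a lift to the universal cover.

\begin{definition}
A \emph{fold} is an immersed arc in an edge that contains exactly one turning gap and has its endpoints on the same leaf. It is \emph{isolated} if $Z$ does not accumulate on its endpoints from outside.

A \emph{cap} is a disc in a face bounded by an arc of $\cG$ and an arc of an edge, called its \emph{base}. Two folds are \emph{parallel} if, together with two arcs of $\cG$, they bound a rectangle in a face. A fold is \emph{dead} if a finite chain of parallelisms, possibly empty, connects it to a fold that is the base of a cap. A point of $Z$ is \emph{live} if it lies in no dead fold.
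\end{definition}

A fold is embedded, except possibly in case (A) when there is a single turning gap. Leaves of $\tL$ separate and blocks are efficient. So every point of $Z$ in a fold is an endpoint of a unique subfold, and the folds at a given turning gap are nested.

\begin{lemma}\label{lem:subfold}
A subfold of a fold that is the base of a cap is again the base of a cap. If $a$ is parallel to $a'$, each subfold of $a$ is the base of a cap or is parallel to a subfold of $a'$. Every dead fold lies in an isolated dead fold.
\end{lemma}

\begin{proof}
Follow the arcs of $\cG$ that start at the two endpoints of the subfold. They stay in the cap or rectangle, and their leaf meets the given fold nowhere else. So they either coincide or end at two points of $a'$ on the same leaf. This proves the first two claims.

If a dead fold is not isolated, the leaves of $\cG$ accumulate from outside on the sides of the rectangles and of the cap in its chain. All slightly larger folds are then dead. Some of them are isolated, since $Z$ is nowhere dense.
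\end{proof}

\subsection{Pushing across a cap}
Suppose that an embedded isolated fold $a$ is the base of a cap $D$. The usual boundary compression pushes the sheets of $\Lambda$ that meet $D$ across the edge. It is an isotopy supported near $D$, with the following effect. The points of $Z\cap a$ and the leaves of $\cG$ in $D$ disappear. At every other copy of $a$ on the boundary of a face, a copy of $\cG\cap D$ is inserted, which joins the two leaves that ended at the endpoints of each subfold.

Call a finite disjoint union $\Omega$ of embedded isolated folds \emph{removable} if some sequence of pushes, along folds contained in $\Omega$, deletes exactly $Z\cap\Omega$. Minimality gives:
\begin{equation}\label{eq:star}
\parbox{0.82\textwidth}{A removable set contains no block, and the two points of $Z$ adjacent to any of its components lie on the same leaf.}
\end{equation}
Indeed, if either assertion failed, the pushes would lower the number of turning gaps.

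\begin{lemma}\label{lem:removable}
Any finite union of isolated dead folds is contained in a removable set.
\end{lemma}

\begin{proof}
All the folds in the chain of an isolated dead fold are isolated. By induction along the chains, it is enough to prove the following. If $\Omega$ is removable, and an isolated fold $a$ is the base of a cap or is parallel to a fold $a'\subset\Omega$, then $\Omega\cup a$ is removable. We may assume that $a\not\subset\Omega$. Let $\Omega'$ be the union of the components of $\Omega$ that do not contain the turning gap of $a$.

Suppose first that $a$ is embedded and misses $\Omega'$. Its endpoints are then outside $\Omega$, so the arcs of $\cG$ that start there are never deleted by the pushes removing $\Omega$. If these arcs end on $a'$, they are joined to each other by the push that deletes the endpoints of $a'$. In both cases $a$ is the base of a cap after $\Omega$ is removed, and one more push removes it.

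Suppose next that $a$ meets $\Omega'$. By \eqref{eq:star}, the closure of the turning gap of $a$ misses $\Omega'$. Since $Z\cap\Omega'$ is open and closed in $Z$, there is a largest subfold $a''$ of $a$ that misses $\Omega'$. It is isolated, and $\Omega\cup a''$ contains a block. By Lemma~\ref{lem:subfold} and the first case, $\Omega\cup a''$ is removable. This contradicts \eqref{eq:star}.

Suppose finally that $a$ is not embedded. We are then in case (A), with a single block. As a subfold of $a$ grows, its endpoints move toward each other along this block. If some embedded subfold contains all of $Z$, we contradict \eqref{eq:star} as before. Otherwise some subfold has both endpoints at one point of $K_i$. The leaf through this point is one-sided, so it is the M\"obius band of a regular closed orbit. Split $\Lambda$ along it. The point becomes a gap whose complement is an embedded isolated fold, and we remove this fold as in the first case. Now $K_i$ lies in the new complementary region, which is a tubular neighborhood of a regular orbit. This contradicts Lemma~\ref{lem:generic}(3).
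\end{proof}

\begin{corollary}\label{cor:live}
In minimal position the following hold.
\begin{enumerate}
\item The live points of each block form a nonempty compact set.
\item The two points of $Z$ adjacent to an isolated dead fold lie on the same leaf.
\item The base of every cap is a fold.
\end{enumerate}
\end{corollary}

\begin{proof}
An isolated fold meets $Z$ in an open subset of $Z$. So (1) follows from compactness, Lemmas~\ref{lem:subfold} and~\ref{lem:removable}, and \eqref{eq:star}. In (2), the fold is either a component of a removable set, and \eqref{eq:star} applies, or a proper subfold of one, and the two points bound the next subfold.

For (3), a base contains at least one turning gap. Suppose that some base contains $k\geq2$ of them, with $k$ least, and take a block between two of these gaps. Every point of the block starts an arc that cuts off a cap with fewer turning gaps, hence with exactly one. So the block has no live point, contrary to (1).
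\end{proof}

\begin{lemma}\label{lem:match}
Let $Q$ be a rectangle in a face, with two opposite sides $\alpha,\alpha'$ in leaves of $\cG$. Suppose that each of its other sides $I,I'$ either lies in an edge or is an efficient arc, which we count as one block. Call an arc of $\cG\cap Q$ \emph{crossing} if it joins $I$ to $I'$.
\begin{enumerate}
\item The sides $I$ and $I'$ meet the same number $r$ of blocks. If these are $B_1,\dots,B_r$ and $B_1',\dots,B_r'$, in order from $\alpha$, then crossing arcs join $B_j$ to $B_j'$.
\item For $3\leq j\leq r-2$, the crossing arcs give an order-preserving bijection between the live points of $B_j$ and those of $B_j'$.
\end{enumerate}
In case (B), item (1) also holds when $\alpha$ is a side of the face in $\partial N$ that misses $\Lambda$.
\end{lemma}

\begin{proof}
The endpoints of crossing arcs form a closed set, and every other point of $Z\cap I$ is an endpoint of the base of a cap. By Corollary~\ref{cor:live}, each block meeting $I$ contains the endpoint of a crossing arc. So every turning gap of $I$ lies between two consecutive crossing arcs, and no other turning gap lies between the same two.

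Between the endpoints of two consecutive crossing arcs, the set $Z\cap I$ is either empty or contained in one maximal cap, whose base is an isolated dead fold. By Corollary~\ref{cor:live}(2), the two arcs lie on the same leaf exactly when there is a turning gap of $I$ between them. The same is true for $I'$. This proves (1), including its last variant.

For (2), let $x\in B_j$ be live. Its arc is crossing and ends at some $y\in B_j'$. Suppose that $y$ is not live. By Lemma~\ref{lem:subfold} it is an endpoint of a dead fold $[y,y']$, with $y'\in B'_{j\pm1}$. If the arc at $y'$ were not crossing, it would bound a cap. The base of this cap is not $[y,y']$, because the arc at $y$ is crossing. So it would contain the turning gap at the other end of $B'_{j\pm1}$, and this block would have no live point. Hence the arc at $y'$ is crossing, and it ends at some $x'\in B_{j\pm1}$. Then $[x,x']$ is a fold parallel to $[y,y']$, and $x$ is not live. This contradiction, and the symmetric argument, prove (2).
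\end{proof}

\section{Efficient position of the cores}\label{sec:cores}

\begin{proposition}\label{prop:cores}
After an isotopy of $\Lambda$, every component of $K$ is efficient.
\end{proposition}

Here a component disjoint from $\Lambda$ counts as efficient.

\begin{proof}
We treat the components one at a time, using the complex (A). Suppose that $K_i$ has $b\geq1$ turning gaps in minimal position. Then $\partial S$ contains $bp$ blocks. Choose a live point in each, and let $Y$ be the set of these points. The leaf of $\cG$ that starts at a point of $Y$ is either an arc that is not boundary-parallel or an infinite ray.

We first truncate the rays. Extend $\cG$ to a foliation of a thin train track neighborhood, transverse to its fibers. The fibers are short, so curves transverse to this foliation are efficient. A ray crosses some fiber twice in the same direction, and hence it meets a closed transversal. Take finitely many closed transversals that meet all the rays from $Y$. Resolve their crossings so that they remain transverse, and discard the components that miss $\cG$. We obtain an efficient multicurve $\sigma$, no component of which is contractible. Cutting $S$ along $\sigma$ gives a surface $S'$ with no disc components and with $\chi(S')=\chi(S)$. In $S'$, the leaves from $Y$ are finitely many disjoint arcs, none of them boundary-parallel.

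The endpoints of these arcs cut $\partial S'$ into intervals. A complementary region $R$ that contains $k$ of the intervals has index $\chi(R)-k/2\leq0$, and the indices add up to $\chi(S)$. Unless $R$ is a rectangle, its index is at most $-k/6$. So at most $6|\chi(S)|$ intervals are not sides of rectangles. Call these intervals bad.

Each component of $\partial S$ that covers $K_i$ contains a bad interval. Otherwise it would bound an annular component of $S'$ made of rectangles. The other boundary of this annulus cannot lie on $\sigma$, by Lemma~\ref{lem:match}(1), and cannot lie on $\partial S$, since $\chi(S)<0$. Therefore some arc $I\subset\partial S$ contains no bad interval and contains at least
$$\frac{bp}{6|\chi(S)|}\geq10b\geq5b+5$$
points of $Y$. The parallel arcs that start on $I$ span a rectangle $Q$. By Lemma~\ref{lem:match}(1), its opposite side $I'$ also lies on $\partial S$.

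Apply Lemma~\ref{lem:match}(2) with $j=3,3+b,\dots,3+5b$. For each of these six indices, an arc joins the first live point of $B_j$ to the first live point of $B'_j$. By periodicity, the six arcs run from one point $x\in K_i$ to one point $y\in K_i$, possibly with $x=y$. They lie in a leaf of $\Lambda$ and have disjoint interiors. Simple loops in a plane, annulus or M\"obius band represent at most five elements of its fundamental group. So two of the arcs are homotopic relative to their endpoints.

The part of $Q$ between these two arcs has two sides that run $k\geq1$ times around $K_i$. Both run in the direction of $K_i$ when oriented as boundary of $Q$, because $\partial S$ is coherently oriented. With $\gamma=[K_i]$, we get a relation $\gamma^kh\gamma^kh^{-1}=1$ in $\pi_1(M)$. But in the fundamental group of a hyperbolic manifold, no nontrivial element is conjugate to its inverse. Hence $b=0$.
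\end{proof}

\section{Finitely many branched surfaces}\label{sec:branched}

Assume that $K$ is efficient. Call $T_i$ \emph{crossed} if $K_i$ meets $\Lambda$. We arrange that $\Lambda$ meets $V_i$ in meridian discs, whose boundaries are Euclidean geodesics of $T_i$ avoiding the vertices of the tiling. For generic $s$, no edge of the tiling is parallel to $s_i$. These edges then project monotonically to $K$, so they are efficient. Put $\Lambda$ in minimal position with respect to the complex (B).

We use the following property of convex ideal polyhedra.

\begin{theorem}[Rivin \cite{Ri}]\label{thm:rivin}
Along a simple circuit in the dual graph of a convex ideal polyhedron, the exterior dihedral angles add up to at least $2\pi$. Equality holds exactly when the circuit is the link of an ideal vertex.
\end{theorem}

\begin{proposition}\label{prop:bounded}
The number of turning gaps on the edges is bounded.
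\end{proposition}

\begin{proof}
Let $E$ consist of the first and last live points of all the blocks. It is enough to bound $|E|$. Let $G$ be the graph with vertex set $E$ whose edges are the arcs of $\cG$ with both ends in $E$.

In a face, the arcs joining two given sides span a rectangle, and an arc that starts at a live point joins two different sides. By Lemma~\ref{lem:match}, only a bounded number of the arcs that start in $E$ fail to end in $E$. We call these arcs missing. In particular $G$ has a bounded number of isolated vertices, and we discard them.

Thicken $G$ inside the leaves of $\Lambda$, and cap each boundary cycle with an abstract disc. By (L1), the resulting closed surface $\Sigma$ is a union of spheres and projective planes. Give each corner of a cycle the sum $\theta$ of the dihedral angles that it spans. The angles at a vertex add up to $2\pi$, so
\begin{equation}\label{eq:GB}
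\sum_{\text{cycles}}\Big(\sum_{\text{corners}}(\pi-\theta)-2\pi\Big)=-2\pi\chi(\Sigma)\leq0.
\end{equation}
A bounded number of corners contain a missing arc, and for them $\pi-\theta\geq-\pi$. At every other corner, $\pi-\theta$ is an exterior dihedral angle, so it has a positive lower bound.

A cycle with no missing arc is a closed path without backtracking in the dual graph of a polyhedron, so it contains a simple circuit. By Theorem~\ref{thm:rivin}, its term in \eqref{eq:GB} is zero if it is the link of an ideal vertex. Otherwise its term is at least a fixed positive multiple of its length. It follows from \eqref{eq:GB} that the cycles that are not links have bounded total length.

It remains to bound the number of links. Glue the discs that they bound along their common edges, to form a surface $A$. Sending each disc to the corresponding polygon of the tiling defines an immersion $A\to\partial N$. So $A$ is orientable, and since it comes from $\Sigma$, its components are planar. None of them is closed, because a sphere does not immerse in a torus. The length of $\partial A$ is bounded, and so the number of components is bounded. Let $A_0$ be a component, lying over $T_i$.

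Suppose that $T_i$ is not crossed. Number the blocks of each edge starting from an end on $T_i$. By the last assertion of Lemma~\ref{lem:match}, all the vertices of $A_0$ lie in blocks with the same number. A block contains at most two points of $E$, so $A_0$ has bounded size.

Suppose that $T_i$ is crossed. A boundary component of $A_0$, pushed slightly inward, is a simple closed curve in a leaf. It is homotopic to its projection to $T_i$, whose class $r$ has bounded length. In $M$ it represents the power $\pm r\cdot s_i$ of $K_i$, so $|r\cdot s_i|\leq2$ by Lemma~\ref{lem:power}. By genericity $r=0$. As $A_0$ is planar, its immersion lifts to the Euclidean plane. Its area is then at most the square of its boundary length, which is bounded.
\end{proof}

\begin{proposition}\label{prop:finite}
After an isotopy, $\Lambda\cap N$ is contained in a compact manifold $U\subset M$ with a one-dimensional foliation by efficient \emph{fibers} transverse to $\Lambda$, such that the following hold.
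\begin{enumerate}
\item $\partial U$ contains a parallel copy of each crossed torus, saturated by fibers.
\item The rest of $\partial U$ is the union of a surface $\partial_hU$ contained in boundary leaves and of annuli $\partial_vU$ saturated by fibers.
\item With its fibers and the identification of the tori in (1), $U$ belongs to a finite list that depends only on $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first make $\Lambda$ meet each polyhedron in discs, by the standard finite step of normalization \cite{Br,Ga2}. Take a sphere just inside the boundary of a polyhedron. It meets $\Lambda$ in circles, and these bound discs in their leaves. The discs miss $K$, since otherwise an efficient lift of $K$ would meet a singular $2$-sphere exactly once. By Reeb stability they form finitely many product families. Surger $\Lambda$ along the circles and discard the spherical leaves. As $N$ is irreducible, the result is isotopic to $\Lambda$ by an isotopy supported in the interior of $N$. In the other polyhedra the operation only deletes whole pieces of leaves, so we can perform it in each polyhedron in turn. It only deletes points of $Z$, and what is left of each block is still efficient.

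Count each edge of the tiling of $\partial N$ as one more block. By Proposition~\ref{prop:bounded}, the number of blocks is bounded. The boundary of a disc of $\Lambda$ in a polyhedron meets each block of that polyhedron at most once. So there are finitely many possible types of discs, where the type is the cyclic sequence of blocks met. The discs of one type span a product $D^2\times I$, whose fibers are parallel to arcs in the blocks. The union $U_0$ of these products is the fibered neighborhood of a branched surface. It belongs to a finite list, and its fibers are efficient.

On a crossed torus, each component of $T_i\setminus U_0$ lies between two consecutive meridians of $\Lambda\cap T_i$. It is either a rectangle or a whole annulus. In the second case $U_0$ determines $s_i$, which does not happen for generic $s$. Extend the fibers across the rectangles, transversely to the meridians. Then obtain $U$ by adding to $U_0$ a collar of each crossed $T_i$ in $V_i$, with the product foliation.
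\end{proof}

\section{The winding of the flow}\label{sec:winding}

Let $U$ be given by Proposition~\ref{prop:finite}. We write $T_i$ also for its copy in $\partial U$. Let $\widehat U\to U$ be the double cover, possibly disconnected, that orients the fibers. The quotient of $T\widehat U$ by the fiber direction is an oriented plane bundle $P$. Along the lifted lamination $\widehat\Lambda$, it is identified with the tangent bundle of the leaves.

\begin{lemma}\label{lem:extend}
The lift of $X$ to $\widehat\Lambda$ extends to a nowhere zero section $\widehat X$ of $P$.
\end{lemma}

\begin{proof}
The complement of $\widehat\Lambda$ in $\widehat U$ has finitely many components. The completion of each is a product $F\times[0,1]$, whose two horizontal sides project injectively to boundary leaves of $\Lambda$. Identify the planes of $P$ along each fiber by a connection. Comparing $X$ at the two ends gives an angle $\vartheta\colon F\to\R/2\pi\Z$. The fibers become arbitrarily short toward the ends of $F$, so $\vartheta$ tends to $0$ there. It is enough to lift $\vartheta$ to a real function that also tends to $0$, since we can then interpolate along the fibers.

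Let $c\subset F$ be a simple closed curve. The degree of $\vartheta$ on $c$ is the difference between the winding numbers of $X$ on $c\times\{1\}$ and on $c\times\{0\}$. If $c$ is essential in $M$, both are zero by (L3). Otherwise lift $c\times[0,1]$ to the universal cover. Its boundary circles lie on distinct leaves, because the fibers are efficient, and they bound discs in these leaves. The discs and the annulus bound a ball in the complementary region, so both discs lie on the same side of the annulus. By (L3) the winding numbers agree again. Hence $\vartheta$ has a real lift.

We can normalize this lift at infinity, because $F$ has at most one end. Indeed, $F\times\{0\}$ is a properly embedded subsurface of a plane or annulus, and its boundary components are circles. So its ends are distinct ends of the leaf. In the universal cover, the fibers over $F$ all join the same two sides of a complementary region. But the two ends of an annular boundary leaf are asymptotic to different sides, since the polygons in (L2) have at least three sides.
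\end{proof}

\begin{proposition}\label{prop:disjoint}
For generic $s$, no torus is crossed.
\end{proposition}

\begin{proof}
Suppose that some torus is crossed. The fibers on a crossed $T_i$ are oriented by $K_i$, so $T_i$ lifts to two tori $T_i^+$ and $T_i^-$. For $u\in H^1(\widehat U;\R)$, define $\rho(u)\in H$ as follows. Its $i$-th component is Poincar\'e dual to $u|_{T_i^+}-u|_{T_i^-}$ if $T_i$ is crossed, and is zero otherwise. Let $\mathcal W\subset H^1(\widehat U;\R)$ be the space of classes whose restriction to $\partial_h\widehat U$ vanishes.

We claim that the rational subspace $\rho(\mathcal W)$ is isotropic. The space $\mathcal W$ is invariant under the deck involution, and $\rho$ vanishes on invariant classes. So it suffices to consider anti-invariant classes $u,u'\in\mathcal W$. The product $u\smile u'$ vanishes on $[\partial\widehat U]$. On $\partial_h\widehat U\cup\partial_v\widehat U$, both classes are dual to combinations of the disjoint cores of the vertical annuli. This part of the boundary therefore contributes nothing. The tori $T_i^\pm$ contribute $\pm\frac12\,\rho(u)\cdot\rho(u')$, and the claim follows. Add to $\cF$ a rational Lagrangian containing $\rho(\mathcal W)$, for each $U$ in the finite list.

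By Lemma~\ref{lem:extend}, the bundle $P$ is trivial. For each member of the list with trivial $P$, fix a nowhere zero section $Y$ of $P$, and finitely many simple closed curves that generate $H_1(\partial_h\widehat U)$. The angle from $Y$ to $\widehat X$ defines a class $u\in H^1(\widehat U;\Z)$. By (L3), the values of $u$ on the chosen curves are bounded. Hence $u$ is at bounded distance from $\mathcal W$, and $\rho(u)$ is at bounded distance from some $\cL\in\cF$.

On $T_i^\pm$, the outward normal is a section of $P$. Let $w_i^\pm\in H^1(T_i;\Z)$ be the class of the angle from this section to $\widehat X$. It differs from $u|_{T_i^\pm}$ by a class that depends only on $Y$. Let $d_i\in H_1(T_i;\Z)$ be dual to $w_i^+-w_i^-$, and put $d_i=0$ if $T_i$ is not crossed. Then $(d_1,\dots,d_m)$ is at bounded distance from $\cL$.

A meridian in $\Lambda\cap T_i$ bounds a disc in its leaf, and $X$ has no zero on this disc. So $w_i^+(s_i)=\pm1$. The orientations of $P$ over the two copies of $T_i$ are opposite, so $w_i^-(s_i)=-w_i^+(s_i)$. Thus $|d_i\cdot s_i|=2$ for every crossed torus. In particular every $d_j$ is within distance $2$ of $\R s_j$. For a crossed $T_i$, the nonzero class $d_i$ is therefore at bounded distance from $\cL+\sum_{j\neq i}\R s_j$. After enlarging $C$, this says that $s$ is exceptional.
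\end{proof}

\section{Flows on generic fillings come from surgery}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
By Lemma~\ref{lem:density}, we may take $s$ generic. By Proposition~\ref{prop:disjoint}, $K$ misses $\Lambda$ after an isotopy. Each $K_i$ is essential, so by (L2) it lies in the complementary region around a singular orbit. By Lemma~\ref{lem:generic}(3) it is a core of this region. Different components lie in different regions, because they are distinct geodesics.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Given a flow on $N(s)$, isotope it so that $K$ is a union of orbits. By Lemma~\ref{lem:gabai}, $|\delta_i\cdot v_i|\leq2c|v|$ for all $v\in\cL_0$, with $c$ as in the proof of Lemma~\ref{lem:generic}. So $\dist(\delta_i,\cL_0)\leq2c$. Genericity gives $|\delta_i\cdot s_i|\geq3$ and $|\delta_i\cdot s_i'|\geq3$, and Theorem~\ref{thm:GF} produces a flow on $N(s')$.

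We check that its class is well defined. Let $h$ be an orbit equivalence, isotopic to the identity, between two flows for which $K$ is a union of orbits. In the orbit space of either flow, $[K_i]$ fixes one point and moves all the stable half-leaves and sectors at that point. So it has no other fixed point, and hence $h(K_i)=K_i$.

By the theorems of Mostow--Prasad and Waldhausen, the restriction of $h$ to the complement of $K$ is isotopic to an isometry. This isometry preserves the slopes, so it extends to a homeomorphism of $N(s)$ that has finite order and is homotopic to the identity. On a closed aspherical manifold whose fundamental group has trivial center, such a homeomorphism is the identity, by a theorem of Borel \cite{CR}. So the two flows are isotopic in the complement of $K$, and they give the same element of $\PA(N(s'))$. Exchanging $s$ and $s'$ gives the inverse map.
\end{proof}

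\begin{proof}[Proof of Corollary~\ref{cor:3}]
A connected cover of $N(s)$ of degree at most $D$ has the form $N'(s')$, where $N'$ is one of finitely many covers of $N$ and $s'$ is the lift of $s$. By Lemma~\ref{lem:density}, for almost every $s$ all these lifts are generic. Every pseudo-Anosov flow on $N'(s')$ then has a singular orbit, so none is Anosov. The last assertion follows from the theorem of Fenley and Potrie \cite{FP} that a closed hyperbolic $3$-manifold with a partially hyperbolic diffeomorphism has an Anosov flow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:4}]
When $m=1$, the members of $\cF$ are lines $\R r_j$, and the distance from $d$ to $\R r_j$ is $|d\cdot r_j|/|r_j|$. We may take $d$ primitive in Definition~\ref{def:exc}, which gives the stated condition. Slopes with bounded intersection number are at bounded distance in the Farey graph, so the exceptions form a bounded set.

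To count them, choose coordinates with $r_j=(0,1)$, and write $s=(p,q)$ and $d=(a,b)$. Then $|a|\leq C$ and $|aq-bp|\leq2$. If $a=0$, then $|p|\leq2$. Otherwise, for each $p\neq0$, the integer $q$ lies in a bounded number of classes modulo $p$. The number of exceptions of length at most $R$ is therefore $O\big(R+\sum_{1\leq p\leq R}R/p\big)=O(R\log R)$.
\end{proof}

\end{document}
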